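\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem*{SSconj}{Sidman--Smith Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\nA}{\mathbf{A}}
\newcommand{\nP}{\mathbf{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\rO}{\mathsf{O}}
\newcommand{\rI}{\mathsf{I}}
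\newcommand{\bO}{\overline{\mathsf{O}}}
\newcommand{\tO}{\widetilde{\mathsf{O}}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Determinantal ideals of the first five secant varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension in a sufficiently ample embedding. We prove that the ideal of the $k$-th secant variety of $X$ is generated by the $(k+2)\times(k+2)$-minors of a catalecticant matrix for every $k\leq 5$. This is the Sidman--Smith conjecture in that range; Agostini and Park proved it for $k\leq 1$. The main step is to show that the Hilbert scheme of at most six points on any smooth variety is reduced and normal. We also show that the Eisenbud--Koh--Stillman statement holds for sufficiently ample embeddings of a reduced curve exactly when its singularities are planar.
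\end{abstract}

\maketitle

\section*{Conventions}
\noindent The ground field $\kk$ is algebraically closed of characteristic zero. Algebras are commutative, associative and unital. A statement holds for \emph{sufficiently ample} line bundles on a projective scheme $X$ if, for some $L_0$, it holds for all $L$ with $L\otimes L_0^{-1}$ ample. We write $X^{(m)}$ for the symmetric product and $X^{[m]}$ for the Hilbert scheme of $m$ points.

\section{Introduction}

\noindent Let $X$ be a reduced projective scheme, embedded by the complete linear system of a line bundle $L=A\otimes B$. The \emph{$k$-th secant variety} $\Sigma_k(X,L)$ is the smallest closed set that contains the span of any $k+1$ points of $X$. Bases $(\alpha_i)$ of $H^0(X,A)$ and $(\beta_j)$ of $H^0(X,B)$ give the \emph{catalecticant matrix} of linear forms
\[
\Cat(A,B):=(\alpha_i\beta_j).
\]
It has rank at most $k+1$ on the span of every subscheme of length at most $k+1$. These spans sweep out the \emph{cactus variety} $\kappa_k(X,L)\supseteq\Sigma_k(X,L)$. Eisenbud--Koh--Stillman \cite{EKS} predicted that for curves of large degree the $(k+2)\times(k+2)$-minors generate the ideal of $\Sigma_k$. Sidman--Smith \cite{SS} extended the prediction to all dimensions. We use the formulation of \cite{AP}.

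\begin{SSconj}
For $X$ smooth and $A,B$ sufficiently ample, the $(k+2)\times(k+2)$-minors of $\Cat(A,B)$ generate $I(\kappa_k(X,A\otimes B))$.
\end{SSconj}

The case $k=0$ is in \cite{SS}, and Raicu \cite{Raicu} treated $k=1$ for $X=\nP^n$. Agostini--Park \cite[Theorem B]{AP} proved the conjecture when $\dim X\leq 2$ or $k\leq 1$, and Choi--Park \cite{CP} made the case $k=1$ effective. For $k=2$, Choi--Lacini--Park--Sheridan \cite{CLPS} showed that the ideal is generated by quartics. For general $k$ there is a set-theoretic result \cite{BBF}, and for $X=\nP^n$ the scheme defined by the minors is understood away from $\kappa_{k-1}$ \cite{BK}. Some restriction on $k$ is necessary: by \cite{BK} and Oszer \cite{Oszer}, that scheme is nonreduced for $X=\nP^{12}$ and $k=25$. Our main result extends the range $k\leq 1$ to $k\leq 5$.

\begin{theoremalpha}\label{thm:A}
Let $X$ be a smooth projective variety of arbitrary dimension, and let $k\leq 5$. If $A,B$ are sufficiently ample, then the $(k+2)\times(k+2)$-minors of $\Cat(A,B)$ generate the ideal $I(\Sigma_k(X,A\otimes B))=I(\kappa_k(X,A\otimes B))$.
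\end{theoremalpha}

In particular these ideals are generated in degree $k+2$, which \cite{CLPS} gives in dimension at least three only for $k\leq 2$. The arguments of \cite{AP} and \cite{CLPS} take place on smooth Hilbert schemes, and their ranges are the ones in which such smoothness is available. Our method does not require it. It also applies to singular curves, where counterexamples were found by Buczy\'nski--Ginensky--Landsberg \cite{BGL}, and there it gives a complete answer.

\begin{theoremalpha}\label{thm:B}
For a reduced projective curve $C$, the following are equivalent.
\begin{enumerate}
\item All singularities of $C$ are planar.
\item For each $k$, the $(k+2)\times(k+2)$-minors of $\Cat(A,B)$ generate the ideal $I(\Sigma_k(C,A\otimes B))$ when $A,B$ are sufficiently ample.
\item The statement in $(2)$ holds for $k=1$.
\end{enumerate}
\end{theoremalpha}

We derive Theorem \ref{thm:A} from the scheme structure of Hilbert schemes of few points.

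\begin{theoremalpha}\label{thm:C}
Let $X$ be a smooth quasi-projective variety and $r\leq 6$. Then the scheme $X^{[r]}$ is reduced, normal and Gorenstein, and it has rational singularities.
\end{theoremalpha}

For threefolds this is due to Katz \cite{Katz} when $r=4$ and to Hu \cite{Hu} when $r=5,6$. Hu also proves that seven points on a threefold give a normal Gorenstein scheme. In arbitrary dimension, the case $r=4$ was asked in \cite[Question 5.1]{Choi}. The lowest degree part of our result extends \cite[Proposition D]{AP} from three points to seven.

\begin{corollaryalpha}\label{cor:D}
Let $d\leq 7$. A symmetric polynomial on $(\nA^n)^d$ that vanishes on the big diagonal is a sum of products of two alternating polynomials. For a smooth projective variety $X$, the smoothable component of $X^{[d]}$ is the blow-up of $X^{(d)}$ along the reduced big diagonal.
\end{corollaryalpha}

We do not determine the largest $k$ for which Theorem \ref{thm:A} holds, and our conditions on $A,B$ are not effective. Remark \ref{rem:seven} explains what is missing for $k=6$.

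\subsection{Strategy of the proofs}
Put $r=k+1$. We first consider an affine version of the problem, in which $H^0(X,L)$ is replaced by the coordinate ring of an affine variety. The second fundamental theorem of invariant theory shows that this version holds for $\nA^n$ if the schemes $\fB_j$ of algebras of rank $j\leq r$ are integral.

The scheme $\fB_r$ is a cone with an action of $\GL_{r-1}$. We compare its coordinate ring with the normalization of its main component by Nakayama's lemma, one irreducible representation at a time. A representation whose highest weight has $p$ positive and $q$ negative entries is detected by invariants of an algebra with $p$ elements and $q$ linear forms. For $r\leq 6$ we have $p+q\leq 5$, so $q\leq 1$ or $p\leq 3$. If $q\leq 1$, we filter by the rank of the linear form and use induction on $r$. If $p\leq 3$, we cut by a regular sequence that places the three elements on the cone $xz=y^2$. There a quiver model and a flatness argument of Gan--Ginzburg \cite{GG} are available.

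Finally we pass to projective varieties. In a fixed degree this is done by Fujita vanishing, as in \cite[Section 4]{AP}. A Koszul complex on the symmetric product shows that only finitely many degrees matter.

\subsection{Organization of the paper}
Section \ref{sec:background} contains preliminaries. Section \ref{sec:criterion} gives the criterion for the affine problem, and Section \ref{sec:cone} treats the quadric cone. Theorem \ref{thm:C} and Corollary \ref{cor:D} are proved in Section \ref{sec:algebras}, Theorem \ref{thm:A} in Section \ref{sec:global}, and Theorem \ref{thm:B} in Section \ref{sec:curves}.

\section{Some background}\label{sec:background}

\subsection{Hankel ideals and multisymmetric functions}
Let $R$ be a reduced algebra of finite type. Let $S(R)$ be the symmetric algebra of the vector space $R$, viewed as a ring of functions on $R^*$. We write $\langle a\rangle\in S(R)_1$ for the element given by $a\in R$. For tuples $a,b\in R^j$, set
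\[
D(a;b):=\det(\langle a_ib_l\rangle)\in S(R)_j,\qquad \Delta_a:=\det(a_i(y_l))\in R^{\otimes j},
\]
where $y_1,\dots,y_j$ are variable points of $\Spec R$. We call the $D(a;b)$ the \emph{$j$-minors}, and we let $I_j(R)$ be the ideal they generate, with $I_0(R)=S(R)$. Let $P_j(R)$ be the ideal of polynomials vanishing on all functionals $\sum_{i=1}^j t_i\ev_{y_i}$. Then $I_{j+1}(R)\subseteq P_j(R)$, with equality for $j=0$, and
\begin{equation}\label{eq:eval}
D(a;b)\Big(\sum_{i=1}^j t_i\ev_{y_i}\Big)=t_1\cdots t_j\,\Delta_a\Delta_b.
\end{equation}
We call $R$ \emph{$r$-good} if $I_{j+1}(R)=P_j(R)$ for all $j\leq r$.

Taking the coefficient of $t_1\cdots t_m$ in $F(\sum_{i=1}^m t_i\ev_{y_i})$ identifies $S(R)_m$ with the ring $\Gamma^m(R):=(R^{\otimes m})^{\fS_m}$. This ring is generated by the power sums $p_c=\sum_i c(y_i)$, $c\in R$. The space $P_j(R)_m$ becomes the ideal of the set of cycles with at most $j$ distinct points. For $m>j$, the space $I_{j+1}(R)_m$ becomes the symmetrization of the ideal of $R^{\otimes m}$ generated by the functions alternating in $y_1,\dots,y_{j+1}$. This is an ideal of $\Gamma^m(R)$ with the same zero set, so its radical is $P_j(R)_m$.

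For $e\in\Gamma^j(R)$, let $e*D(a;b)\in S(R)_j$ correspond to $e\Delta_a\Delta_b$. As $e\Delta_b$ is alternating, this is a linear combination of minors $D(a;b')$. The operation $e\,*$ multiplies the value \eqref{eq:eval} by $e(y_1,\dots,y_j)$.

\begin{lemma}\label{lem:local}
Suppose that the completion of $R$ at each maximal ideal is isomorphic to the completion of some $r$-good algebra at a maximal ideal. Then $R$ is $r$-good.
\end{lemma}

\begin{proof}
A product $R'\times R''$ of $r$-good algebras is $r$-good. Indeed, its matrix $(\langle ab\rangle)$ is block diagonal, so for $j\leq r$ we have
\[
I_{j+1}=\sum_{i+l=j+1}I'_i\otimes I''_l=\bigcap_{i+l=j}\big(I'_{i+1}\otimes S''+S'\otimes I''_{l+1}\big)=P_j.
\]
The middle equality is seen by splitting the two filtrations as vector spaces.

We must show that $I_{j+1}(R)_m\subseteq\Gamma^m(R)$ is radical. This can be tested after completing at each cycle. By the description above, the completed ideal depends only on the completions of $R$ at the points of the cycle. It therefore agrees with the corresponding ideal for a product of $r$-good algebras.
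\end{proof}

\subsection{Relations among brackets}
Let $V=\kk^r$, and write $[v_1,\dots,v_r]$ for the determinant. We need the second fundamental theorem in the following form.

\begin{lemma}\label{lem:SFT}
The multilinear $\SL(V)$-invariants of $N+2r$ vectors and $N$ covectors are spanned by the products of two brackets and $N$ pairings. All linear relations among these products follow from the skew-symmetry of the brackets and from multiples of
\begin{equation}\label{eq:laplace}
\sum_{i=0}^r(-1)^i[w_0,\dots,\widehat{w_i},\dots,w_r]\,\theta(w_i)=0,
\end{equation}
where $\theta$ is one of the covectors or a slot of the second bracket.
\end{lemma}

\begin{proof}
Spanning is the first fundamental theorem. For the relations it suffices to treat one bracket and $N+r$ vectors, since the second bracket is obtained by antisymmetrizing $r$ covectors.

Let $H=\kk^{N+r}$. The formal products, taken skew-symmetric in the bracket, span the multilinear weight space of $\wedge^rH\otimes H^{\otimes N}$. Decompose $H^{\otimes N}=\bigoplus S^\lambda H\otimes[\lambda]$. By Cauchy's formula, the invariants form the multilinear weight space of $\bigoplus_{\ell(\lambda)\leq r}S^{\lambda+(1^r)}H\otimes[\lambda]$.

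The relations \eqref{eq:laplace} for the $l$-th covector span the image of $1-Z_l$, where $Z_l$ is the sum of the transpositions $(i,\,r+l)$ with $i\leq r$. Hence the relations contain the image of $N-\sum_lZ_l$. Consider the Pieri summand of $\wedge^rH\otimes S^\lambda H$ with new boxes in rows $i_1<\dots<i_r$. On it, $\sum_l Z_l$ acts by the difference of contents $\sum_a(\lambda_{i_a}-i_a+a)$. This equals $N$ only if $i_a=a$ for all $a$ and $\ell(\lambda)\leq r$. So the relations kill all the other summands.
\end{proof}

\subsection{The scheme of algebras}\label{subsec:algebras}
Let $\fA_r\subseteq\Hom(S^2V,V)\times V$ be the scheme of algebra structures $(\mu,1)$ on $V$ (see \cite{Poo1}). For $R=\kk[x_1,\dots,x_n]/\mathfrak a$, let $\fA_r(R)\subseteq\fA_r\times V^n$ be the scheme of algebras $E$ together with a homomorphism $R\to E$. A point of $\fA_r(R)\times(V^*)^q$ is \emph{split} if $E\cong\kk^r$.

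An $\SL(V)$-invariant polynomial in $\mu,1,x_i$ and covectors $\xi_1,\dots,\xi_q$ has \emph{weight} $w\geq0$ if scalars act on it as on a product of $w$ brackets. Such invariants are spanned by complete contractions, which we draw as directed graphs. A vertex $\mu$ has two inputs and one output. The vertices $1$ and $x_i$ have one output, $\xi_l$ has one input, and each of the $w$ brackets has $r$ inputs. Every input of a covector or a bracket is the root of a tree, which spells a monomial in the $x_i$. Every other component is an oriented cycle with trees attached, which spells a trace. Thus on $\fA_r(R)\times(V^*)^q$ we have:
\begin{itemize}
\item the $\GL(V)$-invariants are generated by $\tr(a)$ and $\xi_l(a)$, for $a\in R$;
\item over them, the invariants of weight two are generated by $[a][b]$, for $a,b\in R^r$.
\end{itemize}

Every algebra is the direct sum of $\kk\cdot1$ and the kernel of the trace. Fix $V=\kk\oplus U$ and $G=\GL(U)$. Let $\fB_r\subseteq\fA_r$ be the scheme of structures with unit $(1,0)$ and with zero trace on $U$. Then $\fA_r=\GL(V)\times^G\fB_r$, so we may compute invariants on $\fB_r$ with the group $G$. Moreover $\fB_r\times\nA^{r-1}$ is the open subscheme of $(\nA^{r-1})^{[r]}$ on which $1,x_1,\dots,x_{r-1}$ is a basis. In particular $\fB_r$ is smooth and irreducible for $r\leq3$.

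The ring $\rO:=\kk[\fB_r]$ is positively graded by the center of $G$. Its irrelevant ideal $\fm$ corresponds to the algebra with $U^2=0$. The split algebras form a smooth open orbit $\fB_r^\circ\cong G/\fS_r$. Let $\rI\subseteq\rO$ be the prime ideal of its closure, put $\bO=\rO/\rI$, and let $\tO$ be the normalization of $\bO$.

We will use the morphism $\fB_j\to\fB_r$ given by $E'\mapsto E'\times\kk^{r-j}$. If $\fB_j$ is integral and normal, then elements of $\tO$ pull back to regular functions on $\fB_j$, because the pullbacks are rational and integral.

For $r\leq6$ there are finitely many algebras of rank $r$ up to isomorphism \cite{Poo2}. The orbit of $E$ in $\fB_r$ has dimension $(r-1)^2-\dim\Der(E)$.

\begin{lemma}\label{lem:der}
Let $(E,\fn)$ be a local algebra of length $e$ with $2\leq e\leq6$. Then $\dim\Der(E)\geq1$, with equality only if $e=2$, and
\[
\dim\{(x,y,z)\in E^3\mid xz=y^2\}<2e+\dim\Der(E).
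\]
\end{lemma}

\begin{proof}
Let $h=\dim\fn/\fn^2$. If $h=1$, then $\dim\Der(E)=e-1$. If $h\geq2$, then $\dim\Der(E)\geq3$. This follows from $\Hom(\fn/\fn^2,\operatorname{soc}E)\subseteq\Der(E)$, unless $h=2$ and $E$ is Gorenstein. In that case $\dim\Der(E)=\dim\Omega_E\geq\dim\Omega_{E/\fn^2}=3$.

The solutions with $x,y,z$ not all in $\fn$ form a smooth variety of dimension $2e$. If $\fn^2\neq0$, the remaining solutions have dimension at most $3e-4$, and $e-4<\dim\Der(E)$. If $\fn^2=0$, they have dimension $3e-3$, and $\dim\Der(E)=(e-1)^2$.
\end{proof}

It follows that for $2\leq r\leq6$ the closure of $\fB_r^\circ$ has exactly one boundary divisor. Its general point is the Gorenstein algebra $\kk[\epsilon]/(\epsilon^2)\times\kk^{r-2}$, at which $\fB_r$ is smooth.

\section{Determinantal ideals via invariant theory}\label{sec:criterion}

\noindent Consider the following condition on a reduced algebra $R$ of finite type.
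\begin{itemize}
\item[$(*_r)$] For every $q$, a $\GL(V)$-invariant function on the scheme $\fA_r(R)\times(V^*)^q$ that vanishes at all split points is zero.
\end{itemize}
If $\fB_r$ is integral, then every polynomial ring satisfies $(*_r)$.

\begin{proposition}\label{prop:criterion}
If $R$ satisfies $(*_r)$, then $I_r(R)\cap P_r(R)=I_{r+1}(R)$. Hence $R$ is $r$-good if it satisfies $(*_j)$ for $1\leq j\leq r$.
\end{proposition}

\begin{proof}
The second claim follows from the first by induction, since $P_j\subseteq P_{j-1}=I_j$.

Let $M$ be the space of invariants of weight two on the vector space with coordinates $(\mu,1,x_1,\dots,x_n,\varphi)$, where $\varphi\in V^*$. We construct a linear map $\Psi\colon M\to I_r/I_{r+1}$. On graphs we set
\[
\Psi\Big([a][b]\prod_i\tr(c_i)\prod_l\varphi(d_l)\Big):=\Big(\big(\textstyle\prod_ip_{c_i}\big)*D(a;b)\Big)\prod_l\langle d_l\rangle .
\]
This rule is skew-symmetric in each bracket. It is unchanged if we permute vertices of the same kind or the two inputs of a vertex $\mu$. By polarization and Lemma \ref{lem:SFT}, it defines a map on $M$ provided that it respects \eqref{eq:laplace}.

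To check this, cut the $r+1$ edges that are permuted in \eqref{eq:laplace}, and follow the arrows starting from the input $\theta$. The path ends at $\varphi$, ends at the second bracket, enters a cycle, or arrives at one of the cut outputs. In the first three cases the relation is a multiple of
\[
\sum_{i=0}^r(-1)^i[a_0,\dots,\widehat{a_i},\dots,a_r]\,\theta'(ca_i),
\]
where $\theta'$ is $\varphi$, or $[-,b_2,\dots,b_r]$, or $\tr$, respectively. In the fourth case it is a multiple of
\[
\tr(c)[a_1,\dots,a_r]-\sum_{i=1}^r[a_1,\dots,ca_i,\dots,a_r].
\]
In the first case, absorb all traces into $\Delta_b$. The image of the relation is then a combination of multiples of Laplace expansions of minors $D(a_0,\dots,a_r;c,b'_1,\dots,b'_r)$, which lie in $I_{r+1}$. In the other cases, the image is a monomial $\prod\langle d_l\rangle$ times an element of $\Gamma^r(R)$. That element is the value in the algebra $\kk^r$ of the same relation with the factors $\varphi(d_l)$ removed, so it is zero. Thus $\Psi$ is well defined.

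By complete reducibility, the elements of $M$ in the ideal of $\fA_r(R)\times V^*$ are spanned by contractions that involve one of the tensors
\[
\mu(\mu(-,-),-)-\mu(-,\mu(-,-)),\qquad\mu(1,-)-\id,\qquad a(x)\ \ (a\in\mathfrak a).
\]
The map $\Psi$ kills these, because it only sees the elements of $R$ spelled by a graph, and because $p_1=r$.

Now let $F=\sum f_\alpha D(a^\alpha;b^\alpha)\in I_r\cap P_r$, and put $s=\sum f_\alpha(\varphi)[a^\alpha][b^\alpha]$. By \eqref{eq:eval}, $s$ vanishes at all split points. Multiplying $s$ by two determinants of $r$ new covectors each gives a $\GL(V)$-invariant. So $(*_r)$ shows that $s=0$ on $\fA_r(R)\times V^*$. Therefore the class of $F$ in $I_r/I_{r+1}$ is $\Psi(s)=0$.
\end{proof}

\section{Points on the quadric cone}\label{sec:cone}

\noindent Let $Q=\kk[x,y,z]/(xz-y^2)$. The split points of $\fA_r(Q)\times(V^*)^q$ are parametrized, up to isomorphism, by $\cW=(\Spec Q\times\nA^q)^r$. We write $\pi_i=(x_i,y_i,z_i)$ and $t_{li}$ for the coordinates on $\cW$. Let $T\subseteq\kk[\cW]^{\fS_r}$ be the subring generated by
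\[
\tr(a)=\sum_ia(\pi_i),\qquad\xi_l(a)=\sum_it_{li}\,a(\pi_i)\qquad(a\in Q).
\]

\begin{proposition}\label{prop:cone}
Let $r$ and $q$ be arbitrary.
\begin{enumerate}
\item The algebra $Q$ satisfies $(*_r)$.
\item For $g\in(\tO\otimes\kk[V^3\times(V^*)^q])^G$, the function on $\cW$ induced by $g$ belongs to $T$.
\end{enumerate}
\end{proposition}

The first step below is the argument of Gan--Ginzburg \cite{GG}. The third uses a construction of Kraft--Procesi \cite{KP} and equations that go back to Strickland \cite{Str}. For the relation between such quivers and reduced Hilbert schemes of Du Val surfaces, see \cite{CY}.

\begin{proof}
\emph{Step 1: a free module.} Let $V_0=V_1=\kk^r$. Consider triples $(a,b,v)$ with $a\colon V_0\to V_1$, $b\colon V_1\to V_0$ and $v\in V_0$. Let $a^*\colon V_1\to V_0$, $b^*\colon V_0\to V_1$ and $w\in V_0^*$ be the cotangent coordinates. The zero scheme $\mathfrak M$ of the moment map for $\GL(V_0)\times\GL(V_1)$ is given by
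\begin{equation}\label{eq:moment}
aa^*-b^*b=0,\qquad bb^*-a^*a+vw=0.
\end{equation}
The characteristic polynomial of $ba$ makes $\kk[\mathfrak M]$ an algebra over $\Lambda=\kk[x_1,\dots,x_r]^{\fS_r}$.

There are finitely many orbits of triples with $ba$ nilpotent. Indeed, such a pair $(a,b)$ is a direct sum of uniserial representations, of finitely many types. The part of a summand lying in $V_0$ is a cyclic $\kk[ba]$-module, on which the automorphisms of the summand have finitely many orbits.

The fiber of $\mathfrak M$ over $0\in\Spec\Lambda$ is the union of the conormal bundles of these orbits, so it has dimension $2r^2+r$. It is defined by $2r^2+r$ homogeneous equations in $4r^2+2r$ variables. These therefore form a regular sequence, and $\kk[\mathfrak M]$ is free over $\Lambda$. The ring
\[
T':=\kk[\mathfrak M\times(V_0^*)^q]^{\GL(V_0)\times\GL(V_1)}
\]
is a graded direct summand of a free $\Lambda$-module, so it is free as well.

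\smallskip
\emph{Step 2: $T'\cong T$.} Restrict to diagonal $a,b,a^*,b^*$, with $v=(1,\dots,1)$ and $w=0$. Let $x_i,y_i,z_i$ be the entries of $ba$, of $a^*a=bb^*$, and of $a^*b^*$. By the first fundamental theorem, $T'$ is generated by traces of closed paths and by paths from $v$ to $w$ or to some $\xi_l$. Hence restriction maps $T'$ onto $T$.

As $T'$ is free, injectivity can be checked over the geometric generic point of $\Spec\Lambda$. There we may take $a=\id$ and $b=\operatorname{diag}(x_i)$, and the remaining group is a torus. The equations \eqref{eq:moment} determine $a^*$ and the off-diagonal entries of $b^*$, and they impose $v_iw_i=0$. So the torus invariants form the polynomial ring in the $b^*_{ii}$ and the $\xi_{li}v_i$. These restrict to the algebraically independent functions $y_i/x_i$ and $t_{li}$.

\smallskip
\emph{Step 3: proof of $(1)$.} Put $\alpha=(a,\,b^*)$ and $\beta=\binom{a^*}{-b}$. The first equation in \eqref{eq:moment} reads $\alpha\beta=0$. By the fundamental theorems for $\GL(V_1)$, the quotient of the scheme $\{\alpha\beta=0\}$ by $\GL(V_1)$ is the scheme of $2r\times2r$ matrices $N=\beta\alpha$ with
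\[
N^2=0,\qquad\tr N=0,\qquad\wedge^{r+1}N=0.
\]
The last equation follows from the first two over any $\kk$-algebra. To see this, view $N$ as an element $\Omega_N\in\wedge^2(H\oplus H^*)$, with $H$ free of rank $2r$. Let $\iota$ be contraction with the standard symplectic form. Then $\iota(\Omega_N^{r+1})$ is a combination of $(\tr N)\,\Omega_N^r$ and $\Omega_{N^2}\Omega_N^{r-1}$. The Lefschetz operator $\iota$ is injective in degrees above $2r$. So $\Omega_N^{r+1}=0$, which says that $\wedge^{r+1}N=0$.

Now let $\mathsf X,\mathsf Y,\mathsf Z$ be the operators of multiplication by $x,y,z$ in the universal algebra over $\fA_r(Q)$. The matrix
\[
N=\begin{pmatrix}\mathsf Y&\mathsf Z\\-\mathsf X&-\mathsf Y\end{pmatrix}
\]
has square zero and trace zero. Together with $v=1$ and $w=0$, it defines a morphism $\fA_r(Q)\to\mathfrak M/\!\!/\GL(V_1)$. A polynomial in the $\tr(a)$ and $\xi_l(a)$ that vanishes on $\cW$ gives the zero element of $T'$ by Step 2. Hence it vanishes on $\fA_r(Q)\times(V^*)^q$.

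\smallskip
\emph{Step 4: proof of $(2)$.} We may assume $r\geq2$. Since $T$ is free over $\Lambda$, it is enough to show that $g\in T_{\mathfrak p}$ for every prime $\mathfrak p\subseteq\Lambda$ of height one. Let $\Lambda'$ be the localization of $\kk[x_1,\dots,x_r]^{(12)}$ at a prime over $\mathfrak p$. We can choose this prime so that the polynomials
\[
(x-x_1)(x-x_2),\quad x-x_3,\quad\dots,\quad x-x_r
\]
are pairwise comaximal in $\Lambda'[x]$. By linear disjointness, $\kk[\cW]^{\fS_r}\otimes_\Lambda\Lambda'$ is a subring of $\kk(\cW)$. The idempotents of the above factorization are polynomials in $x$ over $\Lambda'$. Hence $T\otimes_\Lambda\Lambda'$ contains
\[
a(\pi_1)+a(\pi_2),\qquad t_{l1}a(\pi_1)+t_{l2}a(\pi_2),\qquad a(\pi_i),\ t_{li}\quad(i\geq3).
\]
The restriction of $g$ to the algebras $E'\times\kk^{r-2}$ with $E'\in\fB_2$ is a regular invariant. By \S\ref{subsec:algebras}, it is a polynomial in the functions just listed. So $g\in T\otimes_\Lambda\Lambda'$. Since $\Lambda'$ is faithfully flat over $\Lambda_{\mathfrak p}$, we get $g\in T_{\mathfrak p}$.
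\end{proof}

\section{Algebras of rank at most six}\label{sec:algebras}

\noindent This section proves the following statement, from which Theorem \ref{thm:C} follows.

\begin{theorem}\label{thm:algebras}
For $r\leq6$, the scheme $\fB_r$ is integral, normal and Gorenstein, with rational singularities.
\end{theorem}

We argue by induction. Throughout the section $4\leq r\leq6$, and the theorem is assumed for smaller ranks. By Proposition \ref{prop:criterion}, polynomial rings are then $(r-1)$-good.

\subsection{The normalization}

\begin{lemma}\label{lem:CM}
The variety $\Spec\tO$ is Gorenstein and has rational singularities.
\end{lemma}

\begin{proof}
The $\fS_r$-cover of $\fB_r^\circ$ is the space of affinely independent points $y_1,\dots,y_r\in U^*$ with sum zero. Let $(u_{ij})$ be the square matrix with columns $y_2-y_1,\dots,y_r-y_1$. Let $\Delta$ be its determinant, and let $du=\bigwedge du_{ij}$. The form
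\[
\theta=du/\Delta^{r-3}
\]
is $\fS_r$-invariant, so it descends to a nowhere vanishing form on $\fB_r^\circ$.

Near a general point of the boundary divisor, write $y_2-y_1=\epsilon\,(1,w_2,\dots,w_{r-1})$. Local coordinates on $\fB_r$ are given by $\epsilon^2$, the $w_i$, and the $y_j-(y_1+y_2)/2$ for $j\geq3$. Here $du$ contains the factor $\epsilon^{r-2}d\epsilon$, and $\Delta$ is $\epsilon$ times a unit. So $\theta$ has neither a zero nor a pole there, and it trivializes the canonical sheaf of $\tO$. Canonical singularities are rational \cite{Elkik}, so it remains to show that $\theta$ is regular on a $G$-equivariant resolution.

An exceptional divisor gives a $G$-invariant divisorial valuation centered on the boundary. Extend it to a normalized valuation $v$ of $K=\kk(u_{ij})$. This is again $G$-invariant, because $G$ is connected. Under such an extension, the number $1+\ord(\theta)$ is multiplied by the ramification index. So we need $1+\ord_v(\theta)>0$.

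Let $\fo\subseteq K$ be the valuation ring. The structure constants lie in $\fo$, so the $\fo$-span of $1$ and $U$ in $K^r$ is a subring of $\fo^r$. For nonempty $S\subseteq\{1,\dots,r\}$, let $E_S\subseteq\fo^S$ be the image of this subring, and let $\nu(S)$ be its colength. Fix $i\in S$. Then $\nu(S)$ is the least valuation of a maximal minor of the matrix with columns $y_j-y_i$, $j\in S\setminus i$. These minors span an irreducible $G$-module, so all of them have valuation $\nu(S)$. Let $\nu_m$ be the average of $\nu(S)$ over $|S|=m$. Note that $\nu_r=v(\Delta)>0$.

For $|S|\geq 2$, put $c_i=\nu(S)-\nu(S\setminus i)$. This is the least valuation of an element of $E_S$ supported in the $i$-th coordinate. We recall the classical conductor inequality $\sum c_i\leq2\nu(S)$. The dual lattice $E_S^\vee\subseteq K^S$ is an $E_S$-module, and a general $\omega\in E_S^\vee$ has $v(\omega_i)=-c_i$ for all $i$. Comparing covolumes in $E_S\,\omega\subseteq E_S^\vee$ gives $\nu(S)-\sum c_i\geq-\nu(S)$, as required. Averaging over $S$ yields $(m-2)\nu_m\leq m\nu_{m-1}$, and hence
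\begin{equation}\label{eq:nu}
\nu_m\geq\frac{m(m-1)}{r(r-1)}\,\nu_r\qquad(2\leq m\leq r).
\end{equation}

Let $f$ be the product of $\Delta$ with the upper left and the lower right minors of $(u_{ij})$ of sizes $1,\dots,r-2$. The antidiagonals of these minors cover each entry exactly once (compare \cite{Knutson}). So $f$ degenerates to $\pm\prod u_{ij}$ under a one-parameter torus. By semicontinuity of the log canonical threshold \cite[\S9.5.D]{Laz}, the divisor of $f$ is log canonical at the origin, and hence everywhere by homogeneity. Thus $1+\ord_v(du)\geq v(f)$. We average this inequality over all orderings of the points and apply \eqref{eq:nu}:
\[
1+\ord_v(\theta)\geq\nu_r+2\sum_{m=2}^{r-1}\nu_m-(r-3)\nu_r\geq\Big(\frac{2(r-2)}3-(r-4)\Big)\nu_r=\frac{8-r}3\,\nu_r>0.\qedhere
\]
\end{proof}

\subsection{Invariants with one covector}

\begin{proposition}\label{prop:one}
Let $\mathsf P=\kk[V^n\times V^*]$, with $n$ arbitrary. Then
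\[
(\rI\otimes\mathsf P)^G\subseteq\fm\rI\otimes\mathsf P\qquad\text{and}\qquad(\tO\otimes\mathsf P)^G\subseteq(\bO+\fm\tO)\otimes\mathsf P.
\]
\end{proposition}

Invariants with no covector are described by the theorem of Domokos and Vaccarino \cite{Dom,Vac} on trace identities. The proof below is a filtered version of that description.

\begin{proof}
Let $R=\kk[x_1,\dots,x_n]$, and let $\varphi$ be the covector. Let $\delta$ be the determinant of the bilinear form $(e,e')\mapsto\varphi(ee')$. When $U^2=0$ this form has rank at most two, so $\delta\in\fm\otimes\mathsf P$.

Let $\mathsf T=S(R)\otimes\Sym(R)$, where the second factor is generated by symbols $\tr(c)$. Sending $\langle a\rangle$ to $\varphi(a)$ gives a surjection $\mathsf T\to(\rO\otimes\mathsf P)^G$. An $r$-minor $D(a;b)$ maps to $\delta[a][b]$.

Fix $0\leq j<r$. Let $Z_j$ be the set of split points with $E=\kk^r$ and $\varphi=\sum_{i\leq j}t_i\ev_{y_i}$. On the tensor product of the span of the $j$-minors with $\Sym(R)$, define commuting $\Sym(R)$-linear operators
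\[
\tau_cD:=\tr(c)D-p_c*D\qquad(c\in R).
\]
On $Z_j$, the operator $\tau_c$ acts as multiplication by $\sum_{i>j}c(y_i)$. Choose polynomials $h_\gamma(\tau)$ whose images under $\tau_c\mapsto p_c$ form a basis of $\Gamma^{r-j}(R)$.

We claim that the image of $I_j\mathsf T$ in $\rO\otimes\mathsf P$ is spanned by the elements
\begin{equation}\label{eq:span}
F\cdot h_\gamma(\tau)D,\qquad F\in S(R),\quad D\text{ a $j$-minor}.
\end{equation}
Since $\tr(c)=\tau_c+p_c*$, this is clear if we allow all polynomials in the $\tau_c$. The kernel of the map $\tau_c\mapsto p_c$ to $\Gamma^{r-j}(R)$ is generated by $\tau_1-(r-j)$ and by the coefficients of $t^{r-j+1}$ in the series $\exp(\tau_{\log(1+tc)})$. Indeed, the polarizations of the latter shorten any product of more than $r-j$ symbols, and products of at most $r-j$ power sums of nonconstant monomials are linearly independent.

These generators send each minor to zero in $\rO\otimes\mathsf P$. For the first one this is clear. For the others, put $u=1+tc$. Then
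\[
\exp(\tau_{\log u})D(a;b)=\det(u)\,D(u^{-1}a;b),
\]
where $\det(u)$ is the determinant of multiplication by $u$. The entries of $\det(u)\wedge^j(u^{-1})$ are minors of $u$ of size $r-j$. So the right side has degree at most $r-j$ in $t$. This proves the claim.

\smallskip
Let $f\in(\rI\otimes\mathsf P)^G$, and suppose that $f$ lies in the image of $I_j\mathsf T$ for some $j<r$. This is true for $j=0$. Write $f=\sum_{\alpha,\gamma}F_{\alpha\gamma}h_\gamma(\tau)D_\alpha$. Since $f$ vanishes on $Z_j$, we get $\sum_\alpha F_{\alpha\gamma}D_\alpha\in P_j$ for each $\gamma$. By \eqref{eq:eval},
\[
\sum_\alpha F_{\alpha\gamma}\,(e*D_\alpha)\in P_j=I_{j+1}\qquad\text{for all }e\in\Gamma^j(R).
\]
Expanding the $h_\gamma(\tau)$, we find that $f$ lies in the image of $I_{j+1}\mathsf T$. After $r$ steps we obtain $f=\delta f'$ with $f'\in\rO\otimes\mathsf P$. Then $f'$ vanishes at all split points, so $f'\in\rI\otimes\mathsf P$. This gives the first inclusion.

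\smallskip
Let $g\in(\tO\otimes\mathsf P)^G$. Suppose that $g$ vanishes on $Z_{j-1}$ for some $j<r$, where $Z_{-1}=\emptyset$. Restrict $g$ to the algebras $E'\times\kk^{r-j}$ with $E'\in\fB_j$ and $\varphi=(\varphi',0)$. This gives a regular function on a normal variety.

Let $\delta'$ be the determinant attached to $\varphi'$. On the split locus it is a unit times $t_1\cdots t_j$. It does not vanish identically over the boundary divisor, whose general algebra is Gorenstein. So the divisor of $\delta'$ is reduced and has dense split locus, and $\delta'$ divides the restriction of $g$. The quotient is an invariant of weight two with coefficients in $\Gamma^{r-j}(R)$. By \S\ref{subsec:algebras} and \eqref{eq:eval}, it follows that $g$ agrees on $Z_j$ with a combination of the elements \eqref{eq:span}.

After subtracting an invariant in $\bO\otimes\mathsf P$, we may thus assume that $g$ vanishes on $Z_j$, and by induction on $Z_{r-1}$. The same divisibility argument on $\Spec\tO$ now gives $g\in\delta\cdot(\tO\otimes\mathsf P)$. This proves the second inclusion.
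\end{proof}

\subsection{Invariants with three vectors}
Fix a basis $u_1,\dots,u_{r-1}$ of $U$.

\begin{proposition}\label{prop:three}
Let $\mathsf P=\kk[U^3\times(U^*)^q]$ and $\xi\in(U^*)^q$, with $q$ arbitrary.
\begin{enumerate}
\item If $g\in(\tO\otimes\mathsf P)^G$, then $g(u_1,u_2,u_3;\xi)\in\bO+\fm\tO$.
\item If $\tO=\bO$ and $f\in(\rI\otimes\mathsf P)^G$, then $f(u_1,u_2,u_3;\xi)\in\fm\rI$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the universal algebra, write $u_1u_3-u_2^2=a_0+\sum a_iu_i$ with $a_i\in\fm$. Put $x=u_1-a_3$, $y=u_2+a_2/2$ and $z=u_3-a_1$. Then
\[
xz-y^2=a_0'+\sum_{i\geq4}a_iu_i,\qquad a_0'=a_0+a_1a_3-a_2^2/4.
\]
The ideal $J=(a_0',a_4,\dots,a_{r-1})\subseteq\fm$ has $r-3$ homogeneous generators. Its zero scheme $V(J)$ parametrizes the algebras in which $u_1,u_2,u_3$ can be translated by scalars so as to satisfy $xz=y^2$. The scalars are then unique.

A point of $V(J)$ in the orbit of $E$ is given by a solution of $xz=y^2$ in $E$ and $r-4$ further vectors of trace zero, subject to linear independence and up to automorphisms of $E$. For split $E$, the dimension of this locus is
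\[
2r+(r-4)(r-1)=(r-1)^2-(r-3).
\]
For each of the finitely many other $E$ the dimension is smaller, by Lemma \ref{lem:der} applied to the local factors. On the $\fS_r$-cover of $\fB_r^\circ$, the scheme $V(J)$ is open in the product of $(\Spec Q)^r$ with an affine space, so it is reduced.

The ring $\tO$ is finite over $\rO$, and it is Cohen--Macaulay by Lemma \ref{lem:CM}. Hence the generators of $J$ form a regular sequence on $\tO$, and $\Spec(\tO/J\tO)$ is reduced with dense split locus.

We view $g$ and $f$ as functions on $V^3\times(V^*)^q$ through the projections to $U$ and $U^*$, and we extend $\xi$ by $\xi(1)=0$. Their values at $(x,y,z;\xi)$ and at $(u_1,u_2,u_3;\xi)$ then agree.

By Proposition \ref{prop:cone}(2), some polynomial $g'$ in the $\tr(a)$ and $\xi_l(a)$ agrees with $g$ on $\cW$. The element $(g-g')(x,y,z;\xi)$ of $\tO$ vanishes on the split locus of $V(J)$. So it lies in $J\tO$, which proves (1).

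By Proposition \ref{prop:cone}(1), we have $f(x,y,z;\xi)\in J\cap\rI$. If $\tO=\rO/\rI$, then the generators of $J$ form a regular sequence modulo $\rI$. Hence $J\cap\rI=J\rI$, which proves (2).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:algebras}]
Let $N\subseteq\tO$ be an irreducible $G$-submodule, whose highest weight has $p$ positive and $q$ negative entries. Then $N^*$ occurs in $\kk[U^p\times(U^*)^q]$. So there is a nonzero invariant $g\in N\otimes\kk[U^p\times(U^*)^q]$. As $p+q\leq r-1\leq5$, we have $q\leq1$ or $p\leq3$.

If $q\leq1$, then Proposition \ref{prop:one} shows that $N$ meets the submodule $\bO+\fm\tO$ nontrivially. If $p\leq3$, regard $g$ as a function of three vectors. The orbit of $(u_1,u_2,u_3)$ is dense in $U^3$, so $g(u_1,u_2,u_3;\xi)\neq0$ for some $\xi$. Proposition \ref{prop:three}(1) then gives the same conclusion. In both cases $N\subseteq\bO+\fm\tO$, by irreducibility. Thus $\tO=\bO+\fm\tO$, and the graded Nakayama lemma gives $\tO=\bO$.

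We repeat the argument for $N\subseteq\rI$, using Propositions \ref{prop:one} and \ref{prop:three}(2). This gives $\rI=\fm\rI$, so $\rI=0$. Hence $\rO=\tO$, and Lemma \ref{lem:CM} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Since $X$ is smooth, an embedding of a finite scheme into $X$ extends along any infinitesimal deformation of that scheme. So the frame bundle of the tautological bundle on $X^{[r]}$ is smooth over $\fA_r=\GL(V)\times^G\fB_r$. Now apply Theorem \ref{thm:algebras}.
\end{proof}

Theorem \ref{thm:algebras}, Proposition \ref{prop:criterion} and Lemma \ref{lem:local} together give the affine form of Theorem \ref{thm:A}.

\begin{theorem}\label{thm:affine}
Every smooth algebra of finite type is $6$-good.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:D}]
The first statement is the equality $I_d(R)_d=P_{d-1}(R)_d$, which holds for all smooth $R$ by Theorem \ref{thm:affine}. By Ekedahl--Skjelnes \cite{ES}, the smoothable component is the blow-up of $X^{(d)}$ along the ideal generated by products of two alternating functions; see also \cite[\S3.3]{AP}. This gives the second statement.
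\end{proof}

\section{From affine to projective varieties}\label{sec:global}

\noindent We use three consequences of Fujita vanishing, recorded in \cite[\S2.2]{AP}. Twisting a fixed coherent sheaf by a sufficiently ample line bundle kills its higher cohomology. The multiplication map of sections of two such twists is surjective. A sufficiently ample line bundle separates all subschemes of a given length.

\begin{theorem}\label{thm:global}
Let $X$ be a reduced projective scheme whose affine open subsets have $r$-good coordinate rings. If $A,B$ are sufficiently ample, then the $(r+1)\times(r+1)$-minors of $\Cat(A,B)$ generate $I(\Sigma_{r-1}(X,A\otimes B))$.
\end{theorem}

\begin{proof}
Put $L=A\otimes B$, $W=H^0(X,L)$ and $S=\Sym W$. Let $P_j(L)=I(\Sigma_{j-1}(X,L))$, with $P_0(L)=S_{>0}$. The bundle $L^{\boxtimes m}$ descends to a line bundle $L^{(m)}$ on $X^{(m)}$. For fixed $m$, this is sufficiently ample when $L$ is. Let $\cP_{j,m}$ be the ideal sheaf of the set of cycles with at most $j$ distinct points. Then
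\[
P_j(L)_m=H^0(X^{(m)},\cP_{j,m}\otimes L^{(m)}).
\]

\emph{Step 1: a fixed degree.} We have $P_r(L)_m=0$ for $m\leq r$, so fix $m>r$. Let $\cN$ be the sheaf of alternating functions on $X^{(r+1)}$. Let $\sigma\colon X^{(r+1)}\times X^{(m-r-1)}\to X^{(m)}$ be the addition map. By goodness, multiplication followed by symmetrization is a surjection
\[
\sigma_*\big((\cN\otimes\cN)\boxtimes\sO\big)\longrightarrow\cP_{r,m}.
\]
For $A,B$ sufficiently ample, its twist by $L^{(m)}$ is surjective on global sections. The map
\[
\wedge^{r+1}H^0(X,A)\otimes\wedge^{r+1}H^0(X,B)\longrightarrow H^0(X^{(r+1)},\cN\otimes\cN\otimes L^{(r+1)})
\]
is then surjective too. Hence the minors generate $P_r(L)$ in degree $m$. It remains to bound the degrees of the generators of $P_r(L)$ independently of $L$.

\smallskip
\emph{Step 2: a module on $X^{(j)}$.} Fix $1\leq j\leq r$. Let $\rho\colon X^j\to X^{(j)}$ be the quotient map, and let $L_i$ be the pullback of $L$ from the $i$-th factor. Inside the algebra $\rho_*\Sym(L_1\oplus\dots\oplus L_j)$, consider the coherent sheaves
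\[
\cE=\big(\rho_*\textstyle\bigoplus_iL_i\big)^{\fS_j},\qquad\cM_0=\cP_{j-1,j}\otimes L^{(j)},\qquad\cM_e=\cE^e\cdot\cM_0.
\]
Let $Y=\Spec R\subseteq X$ be an affine open set on which $L$ is trivial. On $Y^{(j)}$, the sheaf $\cE$ corresponds to $R\otimes\Gamma^{j-1}(R)$. It is generated over $\Gamma^j(R)$ by the elements $\sum_it_ic(y_i)$, $c\in R$. Since $P_{j-1}(R)=I_j(R)$, evaluation as in \eqref{eq:eval} gives
\[
\cM_e(Y^{(j)})=\big(P_{j-1}(R)/P_j(R)\big)_{j+e}.
\]
Choose finitely many such $Y$ so that any $j+e$ points lie in one of them. Comparing \v Cech complexes, we get
\begin{equation}\label{eq:cech}
H^i(X^{(j)},\cM_e)=H^i\big(X^{(j+e)},(\cP_{j-1,j+e}/\cP_{j,j+e})\otimes L^{(j+e)}\big).
\end{equation}

Each fiber of $\cE$ has the form $H^0(L|_\zeta)$, where $\zeta\subseteq X$ is a fiber of $X\times X^{(j-1)}\to X^{(j)}$. These schemes have bounded length, so $W$ generates $\cE$ when $L$ is sufficiently ample.

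We claim that there is a constant $c$, independent of $L$, such that the Koszul complex $\wedge^\bullet W\otimes\bigoplus_e\cM_e$ is exact at $\wedge^iW\otimes\cM_e$ for all $i$ and all $e>c$. At a closed point of $X^{(j)}$, the stalks of $\cE$ and of $\bigoplus\cM_e$ do not depend on $L$, up to isomorphism. Over a local ring, the Koszul complex on any generating set of $\cE$ is a direct sum of shifted copies of the Koszul complex on a minimal one. So it suffices to take $L=\sO_X$ and fixed generators of $\cE$ on a finite affine cover. There the homology is finitely generated over $\Sym\cE$ and is killed by $\cE$. This proves the claim.

\smallskip
\emph{Step 3: the degree bound.} Let $d=\dim X^{(j)}$. By \eqref{eq:cech}, for $L$ sufficiently ample the sheaves $\cM_e$ with $e\leq c+d$ have no higher cohomology. For $e>c+d$, the sequence
\[
\wedge^dW\otimes\cM_{e-d}\longrightarrow\cdots\longrightarrow W\otimes\cM_{e-1}\longrightarrow\cM_e\longrightarrow0
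\]
is exact. By induction on $e$, no $\cM_e$ has higher cohomology.

Let $M=\bigoplus_eH^0(X^{(j)},\cM_e)$, with the $e$-th summand $M_{j+e}$ in degree $j+e$. For $e>c+d+2$, the Koszul complex ending in $\cM_e$ has acyclic terms and is exact in homological degrees at most $d+2$. Its complex of sections is therefore exact in homological degrees $0$ and $1$. So the generators and relations of the $S$-module $M$ have degree at most $m_j:=j+c+d+2$.

For $L$ sufficiently ample, the inclusion $P_{j-1}(L)/P_j(L)\subseteq M$ is an equality in degrees at most $m_j$, and hence in all degrees. The exact sequences
\[
0\longrightarrow P_j(L)\longrightarrow P_{j-1}(L)\longrightarrow M\longrightarrow0
\]
now show, by induction on $j$, that $P_r(L)$ is generated in degrees at most $\max_jm_j$. Step 1 applies to these finitely many degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorems \ref{thm:affine} and \ref{thm:global} with $r=k+1$. The minors generate $I(\Sigma_k)$ and vanish on $\kappa_k\supseteq\Sigma_k$, so the two ideals agree.
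\end{proof}

\begin{remark}\label{rem:seven}
The scheme $(\nA^6)^{[7]}$ is irreducible \cite{CEVV}. If it is also reduced, then Proposition \ref{prop:criterion}, Lemma \ref{lem:local} and Theorem \ref{thm:global} give Theorem \ref{thm:A} for $k=6$. We have not been able to decide this. For $r=7$, the weights with $(p,q)=(4,2)$ satisfy neither $q\leq1$ nor $p\leq3$. For $r=8$, the scheme $\fB_r$ is reducible \cite{CEVV}, so a different approach would be needed.
\end{remark}

\section{Singular curves}\label{sec:curves}

\noindent By Propositions \ref{prop:criterion} and \ref{prop:cone}, the algebra $Q$ is $r$-good for every $r$. By Lemma \ref{lem:local}, so is $R_0=\kk[x,y]$. We now pass from the plane to plane curves.

\begin{proposition}\label{prop:planar}
If $h\in R_0$ is squarefree and nonconstant, then $R=R_0/(h)$ is $r$-good for every $r$.
\end{proposition}

\begin{proof}
It suffices to show that $I_r(R)\cap P_r(R)=I_{r+1}(R)$ for all $r$. Let $\mathsf E$ be the tautological bundle on $(\nA^2)^{[r]}$. We use two known results.
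\begin{itemize}
\item The section of $\mathsf E$ given by $h$ is regular. Its zero scheme $(\Spec R)^{[r]}$ is reduced, and sets of $r$ distinct points are dense in it \cite{AIK,BGS}.
\item The bundles $\mathsf E^{\otimes l}$ have no higher cohomology, and their sections are generated over $\Gamma^r(R_0)$ by $R_0^{\otimes l}$ \cite{Haiman}.
\end{itemize}

Lift an element of $I_r(R)\cap P_r(R)$ to $F=\sum f_\alpha D(a^\alpha;b^\alpha)\in I_r(R_0)$. Then $s=\sum f_\alpha[a^\alpha][b^\alpha]$ is a section of $(\det\mathsf E)^2\otimes\Sym\mathsf E$. By \eqref{eq:eval}, it vanishes on $(\Spec R)^{[r]}$.

Twist the Koszul complex of $h$ by $(\det\mathsf E)^2\otimes\Sym\mathsf E$. Its terms $\wedge^{r-i}\mathsf E\otimes\det\mathsf E\otimes\Sym\mathsf E$ are sums of direct summands of tensor powers of $\mathsf E$, so they are acyclic. Hence $s$ comes from a section of the term with $i=1$. Absorbing symmetric functions into the second bracket, we get
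\[
s=\sum_\beta f'_\beta\,[h,a_2^\beta,\dots,a_r^\beta]\,[b^\beta].
\]
By \eqref{eq:eval} again,
\[
F-\sum_\beta f'_\beta\,D(h,a_2^\beta,\dots,a_r^\beta;b^\beta)\in P_r(R_0)=I_{r+1}(R_0).
\]
The sum maps to zero in $S(R)$, so the image of $F$ lies in $I_{r+1}(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume (1). By finite determinacy, every completed local ring of $C$ is a completed local ring of a reduced affine plane curve. So (2) follows from Proposition \ref{prop:planar}, Lemma \ref{lem:local} and Theorem \ref{thm:global}. Clearly (2) implies (3).

For the last implication we use tangent spaces, as in \cite{BGL}. Suppose that some point of $C$ has embedding dimension at least three. Its embedded tangent space contains a $3$-plane $\Pi$. Every point of $\Pi$ lies on the span of a subscheme of length two, so the $3\times3$-minors vanish on $\Pi$. On the other hand, $\Sigma_1$ is the union of the joins of pairs of components of $C$, possibly equal. Each join is irreducible of dimension at most three and contains a component of $C$. If $\Pi\subseteq\Sigma_1$, then $\Pi$ is such a join, so it contains a component of $C$. This is impossible once $L$ separates five points. Hence (3) fails.
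\end{proof}

\begin{remark}
Since $Q$ is $r$-good for every $r$, Lemma \ref{lem:local} and Theorem \ref{thm:global} also give the statement of Theorem \ref{thm:B}(2) for every projective surface whose singularities are ordinary double points.
\end{remark}

\end{document}
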